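\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,amscd}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\F}{\mathcal F}
\newcommand{\Rad}{\mathcal R}
\newcommand{\Hk}{\mathcal H}
\newcommand{\Oo}{\mathcal O}
\newcommand{\wt}{\mathcal X}
\newcommand{\zz}{\mathfrak z}
\newcommand{\Xo}{\mathring X}
\newcommand{\Zo}{\mathring Z}
\newcommand{\Adm}{\mathit{Adm}}
\newcommand{\ur}{\mathrm{ur}}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\SL}{\mathrm{SL}}
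\newcommand{\SO}{\mathrm{SO}}

\begin{document}
\title[A $p$-adic Harish-Chandra homomorphism]{A Harish-Chandra homomorphism for spherical varieties over $p$-adic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Knop, the invariant differential operators on a spherical variety $X$ are parametrized by the invariants of its little Weyl group $W_X$. Sakellaridis conjectured an analog for split $p$-adic groups, in which the Hecke algebra of the dual group of $X$ acts on the unramified vectors of $C_c^\infty(X)$.

We prove this conjecture in a stronger form: the algebra acts canonically, by $G$-endomorphisms, on the entire unramified Bernstein component of $C_c^\infty(X)$. The result holds for every quasi-affine spherical variety, homogeneous or not, smooth or not, in every residue characteristic. The main tool is a subrepresentation theorem, which reduces the Iwahori-spherical spectrum to Levi subgroups with one family of exceptions, the products of even-dimensional quadrics.
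\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}
Let $G$ be a split connected reductive group over a finite extension $k$ of $\mathbb Q_p$, with Borel subgroup $B=AU$ and Weyl group $W$. Let $X$ be a quasi-affine \emph{spherical} $G$-variety, that is, a normal one with an open $B$-orbit $\Xo$. Over the real numbers, harmonic analysis on such a space begins with the following result, where $\mathfrak a_X^*$ is the span of the weights of $B$ on $k(X)$ and $W_X\subset W$ is the little Weyl group.

\begin{theorem*}[Knop \cite{Kn94}]
The invariant differential operators on a smooth complex spherical variety form an algebra isomorphic to $\CC[\rho+\mathfrak a_X^*]^{W_X}$. The centre $\CC[\mathfrak a^*]^W$ of the enveloping algebra maps to it by restriction.
\end{theorem*}

Thus $X$ may have more invariant operators than the group provides. Over $k$ there are no differential operators. The place of the enveloping algebra is taken by the Bernstein centre. Its factor $\CC[A^*]^W$, where $A^*$ is the torus of unramified characters of $A(k)$, acts on the summand $C_c^\infty(X)_\ur$ generated by the Iwahori-invariant functions on $X(k)$.

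Sakellaridis \cite{Sa08} showed that the irreducible quotients of $C_c^\infty(X)_\ur$ \emph{in general position} are parametrized by copies of $\Adm_X/W_X$. Here $\Adm_X$ is a translate of a subtorus $A_X^*\subset A^*$; it equals $\delta^{-1/2}A_X^*$ if $\Xo$ has a $B$-invariant measure. One thinks of
$$\zz(X):=\CC[\Adm_X]^{W_X}$$
as the unramified Hecke algebra attached to the dual group of $X$. He conjectured that $\zz(X)$ acts on the vectors fixed by a hyperspecial subgroup $K$.

An element of $\zz(X)$ clearly defines a multiplier on the generic spectrum. The problem is whether this multiplier preserves compact support. That depends on the special parameters, at which $\Adm_X/W_X\to A^*/W$ may ramify or identify points, and the generic theory does not see them.

\subsection{The Harish-Chandra homomorphism}
For a $B$-orbit $Y\subset X$, let $\Rad_Y\phi$ be the collection of integrals of $\phi$ over the $U$-orbits in $Y$. If $\phi$ is Iwahori-invariant, $\Rad_Y\phi$ lies in a module over $\CC[\Adm_Y]$, where $\Adm_Y\subset A^*$ is again a translate of a subtorus and $\Adm_{\Xo}=\Adm_X$ (see \S\ref{ssradon}). Our main result is:

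\begin{theorem}\label{main}
Let $X$ be a quasi-affine spherical $G$-variety. For every $f\in\zz(X)$ there is a unique $G$-endomorphism $D_f$ of $C_c^\infty(X)_\ur$ for which there exist $f_Y\in\CC[\Adm_Y]$, with $f_{\Xo}=f$, such that
$$\Rad_Y(D_f\phi)=f_Y\cdot\Rad_Y\phi$$
for all $B$-orbits $Y$ and all Iwahori-invariant $\phi$. The map $f\mapsto D_f$ is an injective homomorphism of algebras. If $f$ is the restriction of $z\in\CC[A^*]^W$, then $D_f$ is the action of $z$.
\end{theorem}

Call an endomorphism $D$ of the $\Hk(G,K)$-module $C_c^\infty(X)^K$ \emph{geometric} if $\Rad_{\Xo}\circ D$ is a multiple of $\Rad_{\Xo}$ by a rational function on $\Adm_X$. The functionals $S_\chi$ of \cite{Sa08} are the Mellin transforms of $\Rad_{\Xo}$, so this is the notion of \cite[\S6.3]{Sa08}. There $B(k)$ is assumed to be transitive on $\Xo(k)$, which we do not need.

\begin{corollary}[Sakellaridis' conjecture]\label{conj}
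The map $f\mapsto D_f$ identifies $\zz(X)$ with the ring of geometric endomorphisms, and the following diagram commutes:
$$\begin{CD}
\CC[A^*]^W @>>> \CC[\Adm_X]^{W_X}\\
@V{\wr}VV @VV{\wr}V\\
\Hk(G,K) @>>> \big(\mathrm{End}_{\Hk(G,K)}\,C_c^\infty(X)^K\big)^{\mathrm{geom}}.
\end{CD}$$
\end{corollary}

The theorem says more than the conjecture. It makes the Iwahori-invariants of $C_c^\infty(X)$ into a coherent sheaf on $\Adm_X/W_X$, including the torsion which the generic spectrum misses. In particular the periods of \emph{every} Iwahori-spherical representation decompose canonically according to the lifts of its Satake parameter to $\Adm_X/W_X$ (\S\ref{sscons}).

\subsection{A subrepresentation theorem}
Call a regular $B$-eigenfunction $F$ on $X$ \emph{non-central} if its weight is not a character of $G$. The open set $X_F=\{F\ne0\}$ is then a product $X_L\times U_P$, where $P=LU_P$ is a proper parabolic subgroup and $X_L$ is a spherical $L$-variety. We call $X_L$ a \emph{Levi variety} of $X$. The following is a simplified form of Theorem \ref{invisible}.

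\begin{theorem}\label{introsub}
Let $X$ be homogeneous, and let $C_c^\infty(X)\to\pi$ be an irreducible quotient with Iwahori-fixed vectors. Suppose that the induced map $C_c^\infty(X_F)_{U_P}\to\pi_{U_P}$ is zero for every non-central $F$. Then the orbits of the derived group on $X$ are finite quotients of a (possibly empty) product of quadrics $\SO_{2n}\backslash\SO_{2n+1}$, $n\ge1$, and $\SL_3\backslash G_2$. Moreover, the space of Iwahori-fixed vectors of $\pi$ is one-dimensional.
\end{theorem}

This allows an induction on the semisimple rank of $G$. A Levi variety of a homogeneous space need not be homogeneous, so the generality of Theorem \ref{main} is needed even if one only cares about spaces $H\backslash G$. Section \ref{secrank} treats minimal parabolics, Section \ref{secsub} the subrepresentation theorem, and Section \ref{secquad} the exceptional orbits. The induction is carried out in Section \ref{secproof}.

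\subsection{Earlier work}
The generically multiplicity-free case of the conjecture, and the varieties induced from it, are treated in \cite[\S6.3]{Sa08}. There the operators come from the Hecke algebra of $G$ or of a Levi subgroup. In \cite[\S8]{Sa13} the conjecture is deduced from an explicit formula for spherical functions, for affine homogeneous $X$ satisfying hypotheses of good reduction and further combinatorial conditions.

Delorme, Harinck and Sakellaridis \cite{DHS21}, building on \cite{SV17}, constructed a relative Bernstein centre for homogeneous wavefront varieties which are strongly factorizable and satisfy a generic injectivity condition. This class contains the symmetric spaces. The hypotheses of \cite{Sa13} and \cite{DHS21} are still in force in recent work on distinguished unramified representations \cite{Bo26}. A categorical action of the dual group of $X$ appears in \cite{GN10}, and one is predicted by \cite{BZSV} for suitable smooth affine $X$.

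Theorem \ref{main} removes all these conditions on $X$. On the other hand, \cite{DHS21} treats all Bernstein components, while we treat only the unramified one, and we do not consider twists by additive characters.

The reduction to rank one along Knop's action comes from \cite{Sa08}. So does the injectivity of $\Rad_{\Xo}$ on $K$-invariants, for which we give a different proof. The use of invariant theory in Lemma \ref{topweight} is the ``shifting trick'' from the theory of moment polytopes; see Mumford's appendix to \cite{Ne84}.

\subsection{Some notation}
We write $\mathfrak o$, $\varpi$, $q$ for the integers of $k$, a uniformizer, and the order of the residue field. Groups act on varieties on the right. A variety and its set of $k$-points are denoted by the same letter when no confusion can arise. Let $G'$ be the derived group, $A'=A\cap G'$, $A_0=A(\mathfrak o)$ and $K=G(\mathfrak o)$. Let $I\supset B(\mathfrak o)$ be the Iwahori subgroup and $\delta=|2\rho|$ the modular character of $B$. Averaging over $K$ is denoted by $e_K$.

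We fix an open embedding of $X$ in a normal affine $G$-variety $X^a$ and put $\Oo=k[X^a]$. References to \cite{Sa08} use the numbering of the arXiv version.

\section{Borel orbits and horospherical transforms}

\subsection{Knop's action}\label{ssknop}
We recall some facts from \cite{Kn95} and \cite[\S\S2--3]{Sa08}. There are finitely many $B$-orbits on $X$, and the $G$-orbits are spherical. For a $B$-orbit $Y$, the weights of the $B$-eigenfunctions on $Y$ form a lattice $\wt(Y)$, whose rank is the \emph{rank} of $Y$. The quotient $Y/U$ is a torsor under the split torus with character group $\wt(Y)$.

The $B$-orbits of maximal rank, and the open $B$-orbit $\Zo$ of each $G$-orbit $Z$, have $k$-points. Orbits without $k$-points are omitted from all index sets. By \cite[Theorem 2.4.1 and Lemmas 3.7.3, 3.7.4]{Sa08}:
\begin{equation}\label{dense}
\parbox{0.85\textwidth}{$\Xo(k)$ is dense in $X(k)$, and the closure of each $B(k)$-orbit in $\Xo(k)$ meets every $G$-orbit.}
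\end{equation}

Let $\alpha$ be a simple root, $s$ its reflection, and $O$ an orbit of the minimal parabolic $P_\alpha$, with open $B$-orbit $Y^+$. According to the image in $\mathrm{PGL}_2$ of a stabilizer, $O$ has one of four types.
\begin{description}
\item[Type G] The image is $\mathrm{PGL}_2$, and $O=Y^+$.
\item[Type U] It lies between a Borel subgroup and its unipotent radical. Then $O=Y^+\cup Y^-$, with two orbits of the same rank.
\item[Type T] It is a torus. There are two more orbits, of smaller rank.
\item[Type N] It is the normalizer of a torus. There is one more orbit, of smaller rank.
\end{description}
In Knop's action of $W$, the reflection $s$ exchanges $Y^+$ and $Y^-$ in type U, and fixes $Y^+$ otherwise. One has $\wt(wY)=w\wt(Y)$. The action is transitive on the orbits of maximal rank. The stabilizer of $\Xo$ is $W_X\ltimes W_{L(X)}$, where $L(X)$ is the standard Levi subgroup whose coroots are those orthogonal to $\wt(\Xo)$. The elements of $W_X$ are those of minimal length in their $W_{L(X)}$-cosets.

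\subsection{Jacquet modules}
Let $R=\CC[A^*]$, with basis $\theta_a$, $a\in A/A_0$, and let $R'\subset R$ be the span of the $\theta_a$ with $a\in A'$. The Iwahori--Hecke algebra $\Hk$ is generated by $R$ and the elements $T_\alpha$, which satisfy $(T_\alpha-q)(T_\alpha+1)=0$. With $\xi=\theta_{\check\alpha(\varpi)}$, Bernstein's relation \cite{Lu89} says that
\begin{equation}\label{bern}
\tau:=(1-\xi^{-1})T_\alpha-(q-1)\quad\text{satisfies}\quad \theta\tau=\tau\theta^s\qquad(\theta\in R).
\end{equation}
Let $\Hk_\alpha$ be the subalgebra generated by $R$ and $T_\alpha$. The ring $R^s$ is central in it.

The functor $V\mapsto V^I$ is an equivalence from the unramified component to the category of $\Hk$-modules. For every smooth $V$ and every standard parabolic $P=LU_P$, the projection $V^I\to(V_{U_P})^{I\cap L}$ to the normalized Jacquet module is an isomorphism of modules over the Iwahori--Hecke algebra of $L$ \cite{Bo76,BK98}.

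For a locally closed $B(k)$-stable subset $\Omega\subset X(k)$ we put
$$\M(\Omega)=\big(C_c^\infty(\Omega)_U\big)^{A_0}\otimes\delta^{-1/2}.$$
This is an $R$-module, and an $\Hk_\alpha$-module if $\Omega$ is $P_\alpha$-stable. We identify $\M(X)$ with $C_c^\infty(X)^I$, and write $\M(X)^K$ for $C_c^\infty(X)^K$. For $\Omega'$ open in $\Omega$ there is an exact sequence
\begin{equation}\label{exact}
0\to\M(\Omega')\to\M(\Omega)\to\M(\Omega\smallsetminus\Omega')\to0.
\end{equation}
By partitions of unity, $\M(\Omega_1\cup\Omega_2)=\M(\Omega_1)+\M(\Omega_2)$ for open subsets. By \eqref{exact}, $\M(\Omega_1\cap\Omega_2)=\M(\Omega_1)\cap\M(\Omega_2)$.

\subsection{Horospherical transforms}\label{ssradon}
The $U$-orbits, or \emph{horocycles}, are closed in $X^a$, so compactly supported functions can be integrated over them. For a $B$-orbit $Y$ this gives an $R$-linear map
$$\Rad_Y:\M(X)\to\F_Y.$$
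Here $\F_Y$ is the space of all $A_0$-invariant sections of the line bundle on $(Y/U)(k)$ whose fibres are dual to the lines of invariant measures on horocycles, again twisted by $\delta^{-1/2}$. The compactly supported sections form $\M(Y)$. The ring $R$ acts on $\F_Y$ through $R_Y:=\CC[\Adm_Y]$, where
\begin{equation}\label{adm}
\Adm_Y=\{\chi\in A^*:\ \chi^{-1}\delta^{1/2}|_{B_y}=\delta_{B_y}\},\qquad y\in Y.
\end{equation}
This is a translate of a torus of dimension $\operatorname{rk}Y$, and $\M(Y)$ is free of finite rank over $R_Y$. In particular $\M(X)$ is finite over $R^W$. In type U we have $\Adm_{Y^+}=s\Adm_{Y^-}$. In types T and N we have $\Adm_Y\subset\Adm_{Y^+}$ for all $Y\subset O$ \cite[\S4.4]{Sa08}.

\begin{lemma}\label{basic}
\begin{enumerate}
\item The $R_Y$-module $\Rad_Y\M(X)$ is torsion-free, and $\Rad_Y\M(X)^K\ne0$.
\item Let $\Sigma\subset X(k)$ be closed and $B(k)$-stable. The image of $m\in\M(X)$ in $\M(\Sigma)$ is zero if and only if the transforms of $m$ vanish on $\Sigma$.
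\item If $Y$ is open in $\Sigma$ and the transforms of $m$ vanish on $\Sigma\smallsetminus Y$, then $\Rad_Ym$ has compact support.
\end{enumerate}
\end{lemma}

\begin{proof}
The weights of the eigenfunctions in $\Oo|_Y$ generate $\wt(Y)$, and these functions are bounded on the support of $\Rad_Ym$. So on each $A$-orbit this support lies in a translate of a strictly convex cone. By looking at an extreme point, we see that a non-zero Laurent polynomial cannot kill a non-zero section of this kind. Also $\Rad_Y(1_{yK})\neq0$ for $y\in Y$, by positivity. This proves (1). Parts (2) and (3) follow from \eqref{exact} by induction on the number of orbits, as in \cite[Lemma 4.7.4]{Sa08}.
\end{proof}

\subsection{Levi varieties}\label{sslevi}
Let $F\in\Oo$ be a non-central eigenfunction and $P=LU_P$ the stabilizer of its line. By the local structure theorem \cite{BLV86}, $X_F\simeq X_L\times U_P$ for a closed $L$-stable subvariety $X_L\subset X_F$, which is quasi-affine and spherical.

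The $B$-orbits on $X_F$ correspond to the Borel orbits on $X_L$, with the same ranks and the same types for the simple roots of $L$. Integration over $U_P$ identifies $\M(X_F)$ with the module $\M(X_L)$ formed for the group $L$, compatibly with the transforms. The two actions of $R$ differ by the character $\delta_P^{1/2}$ of $L$, which we suppress.

\section{Minimal parabolic subgroups}\label{secrank}

Fix $\alpha$, write $P_\alpha=L_\alpha U_{P_\alpha}$, and put $K_\alpha=K\cap L_\alpha$, $I_\alpha=I\cap L_\alpha$ and $e_\alpha=(T_\alpha+1)/(q+1)$. Let $O$ be a $P_\alpha$-orbit. Integration over the $U_{P_\alpha}$-orbits in $O$ gives an $\Hk_\alpha$-linear map
$$\rho_O:\M(X)\to\mathcal S(O),$$
where $\mathcal S(O)$ is the space of all $I_\alpha$-invariant sections of an equivariant line bundle on $O/U_{P_\alpha}$. Its compactly supported elements form $\M(O)$. For $Y\subset O$, the map $\Rad_Y$ is $\rho_O$ followed by integration over the orbits of the root group $U_\alpha$. We denote the latter integration by $\Rad_Y$, too.

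In type G, $T_\alpha$ acts on $\mathcal S(O)$ by $q$. In \S\S\ref{sstree}--\ref{ssTN} we assume that $O$ is not of type G.

\subsection{The tree}\label{sstree}
Let $x\in O$ and $\Phi\in\mathcal S(O)$. We regard $g\mapsto\Phi(xg)$ as a function on $\SL_2(k)$, and its support as a set of vertices $g\SL_2(\mathfrak o)$ in the tree. An end $gB$ of the tree is \emph{special} if $xg\notin Y^+$. There are at most two special ends. Call $\Phi$ \emph{tame} if, for every $x$, this set of vertices accumulates only at special ends. For tame $\Phi$ the integral $\Rad_{Y^+}\Phi$ is a finite sum.

\begin{lemma}\label{tree}
\begin{enumerate}
\item The function $\xi$ is not constant on $\Adm_{Y^+}$, and all elements of $\rho_O\M(X)$ are tame.
\item A tame $K_\alpha$-invariant $\Phi$ with $\Rad_{Y^+}\Phi=0$ is zero.
\item $e_\alpha\M(O)=e_\alpha\M(Y^+)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose a non-zero $B$-eigenfunction $F\in\Oo|_O$ vanishing on $O\smallsetminus Y^+$. Its weight $\lambda$ satisfies $\langle\lambda,\check\alpha\rangle\ge0$. Equality would make $F$ an eigenfunction of $P_\alpha$, and then $Y^+=O$. So $\langle\lambda,\check\alpha\rangle>0$, which gives the first claim.

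Vertices converging to an end $gB$ can be written as $g_n\check\alpha(t_n)\SL_2(\mathfrak o)$ with $g_n\to g$ and $|t_n|\to\infty$. If the end is not special then $F(xg)\ne0$, so $|F(xg_n\check\alpha(t_n))|\to\infty$. But $F$ is bounded on the support of $\rho_Om$.

(2) Suppose $\Phi(x)\neq0$. One of the $q+1\ge3$ branches at the base vertex contains no special end, so the support is finite there. In the union of this branch and the base vertex, take a farthest vertex $v$ of the support. Choose $g$ with $g\SL_2(\mathfrak o)=v$ such that $gB$ is an end of the branch lying beyond $v$. The vertices $gu\SL_2(\mathfrak o)$ with $u\in U_\alpha(k)\smallsetminus U_\alpha(\mathfrak o)$ lie beyond $v$. Hence $\Rad_{Y^+}\Phi(xg)$ is a non-zero multiple of $\Phi(xg)\ne0$.

(3) For the same reason as in (2), one of the $q+1$ discs $gI_\alpha B/B$, $g\in K_\alpha/I_\alpha$, contains no special end. So each $K_\alpha$-orbit on $O$ contains an $I_\alpha$-orbit lying in $Y^+$.
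\end{proof}

\begin{corollary}\label{Kgen}
For every $G$-orbit $Z$ we have $\M(Z)^K=e_K\M(\Zo)$. If $m\in\M(X)^K$ and $\Rad_{\Zo}m=0$, then $\Rad_Ym=0$ for all $Y\subset Z$.
\end{corollary}

\begin{proof}
Every non-open $B$-orbit $Y\subset Z$ is non-open in $O=YP_\alpha$ for some $\alpha$. So the second claim follows from Lemma \ref{tree}(2) by descending induction on $d=\dim Y$.

For the first, let $\Omega_d\subset Z$ be the union of the $B$-orbits of dimension $\ge d$. Let $\Omega$ be the union of $O$ and the $P_\alpha$-orbits of dimension $\ge d+2$. It is an open neighborhood of $Y$, and $\Omega\smallsetminus O\subset\Omega_{d+1}$. By Lemma \ref{tree}(3) and \eqref{exact}, $e_\alpha\M(\Omega)\subset e_\alpha\M(\Omega_{d+1})$. Since $e_Ke_\alpha=e_K$, summing over $Y$ gives $e_K\M(\Omega_d)=e_K\M(\Omega_{d+1})$.
\end{proof}

\subsection{Type U}\label{ssU}
Here $\mathcal S(O)$ is the space of $I_\alpha$-invariants in the representation of $L_\alpha$ obtained by normalized induction from $\F_{Y^-}$. Its elements are functions $\Phi:L_\alpha\to\F_{Y^-}$, determined by $\Phi(1)$ and $\Phi(s)$. We have $\Rad_{Y^-}\Phi=\Phi(1)$. Under the natural $s$-semilinear identification of $\F_{Y^-}$ with $\F_{Y^+}$, we have $\Rad_{Y^+}\Phi=\int_{U_\alpha}\Phi(su)\,du$. Giving $U_\alpha(\mathfrak o)$ volume one, we find:
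\begin{equation}\label{typeU}
\text{if }\Phi(1)=0,\text{ then }\Rad_{Y^+}\Phi=\Phi(s)\text{ and }\Rad_{Y^-}T_\alpha\Phi=q\,\Phi(s).
\end{equation}
In particular, a tame $\Phi$ is determined by its two transforms.

An element $f\in R_{Y^-}$ acts on the values of $\Phi$; we write $f*\Phi$. This operation commutes with $\Hk_\alpha$. It multiplies $\Rad_{Y^-}\Phi$ by $f$, and $\Rad_{Y^+}\Phi$ by $f\circ s$. It preserves tameness, being a linear combination of operators induced by $L_\alpha$-automorphisms of $O/U_{P_\alpha}$.

\subsection{Types T and N}\label{ssTN}

\begin{lemma}\label{TN}
Let $O$ be of type T or N. Then $\Adm_{Y^+}$ is $s$-stable. There are $z\in R^W$, non-zero in $R_{Y^+}$, and an $s$-semilinear endomorphism $\gamma$ of $\F_{Y^+}$ such that
\begin{equation}\label{fe}
z^2\,\Rad_{Y^+}(\tau m)=\gamma(z\,\Rad_{Y^+}m)\qquad(m\in\M(X)).
\end{equation}
If $\Rad_{Y^+}m=0$, then $\rho_O(T_\alpha m)=-\rho_Om$.
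\end{lemma}

\begin{proof}
The other orbits $Y\subset O$ have smaller rank, so we can choose $z$ vanishing on their varieties $\Adm_Y$. Then $z\M(O)\subset\M(Y^+)$, and $\gamma=z\tau$ is a semilinear endomorphism of $\M(Y^+)$. Equation \eqref{fe} is clear for $m\in\M(O)$.

The module $\M(Y^+)$ is spanned by the translates of finitely many elements, and $s$ preserves $\wt(Y^+)$. Therefore $\gamma$ takes locally finite sums to locally finite sums, and it extends to $\F_{Y^+}$. For general $m$, write $\rho_Om=\sum\Phi_j$ as the sum of its restrictions to $I_\alpha$-orbits. A horocycle meets a compact subset of $X$ in a compact set. So for $h\in\Hk_\alpha$, the sum $\sum\Rad_{Y^+}(h\Phi_j)$ is locally finite and equals $\Rad_{Y^+}(hm)$. Summing \eqref{fe} over the $\Phi_j$ proves it for $m$.

On $K$-invariants, $\tau$ acts by $1-q\xi^{-1}$, which is non-zero in $R_{Y^+}$. By Lemma \ref{basic}(1), $\gamma\ne0$. Since $\gamma$ is semilinear and $\M(Y^+)$ is free, the ideal of $\Adm_{Y^+}$ is $s$-stable.

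If $\Rad_{Y^+}m=0$, then \eqref{fe} and \eqref{bern} give $z^2(1-\xi^{-1})\Rad_{Y^+}T_\alpha m=0$. Hence $\Rad_{Y^+}T_\alpha m=0$, and $\rho_O(e_\alpha m)=0$ by Lemma \ref{tree}(2).
\end{proof}

\subsection{Compatible families}
We allow type G again.

\begin{definition}
A family of functions $f_Y\in R_Y$ is \emph{compatible on $O$} if:
\begin{itemize}
\item in type U, $f_{Y^+}=f_{Y^-}\circ s$;
\item in types T and N, $f_{Y^+}$ is $s$-invariant and restricts to $f_Y$ for all $Y\subset O$.
\end{itemize}
There is no condition in type G. A family is \emph{compatible} if this holds for all $\alpha$ and $O$.
\end{definition}

In types T and N, the condition says that the $f_Y$ are the restrictions of one element $f_O\in R^s$. For a family indexed only by the orbits of maximal rank, we impose only the conditions that involve those orbits.

\begin{lemma}\label{top}
The map $(f_Y)\mapsto f_{\Xo}$ is a bijection from compatible families on the orbits of maximal rank to $\zz(X)$.
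\end{lemma}

\begin{proof}
Let $W^X$ be the set of minimal representatives of $W/W_{L(X)}$, and let $w\in W^X$. If $sw\notin W^X$, then $w^{-1}\alpha$ is a simple root of $L(X)$. In that case $s$ fixes $w\Xo$ and $\check\alpha\perp\wt(w\Xo)$, so $(w\Xo)P_\alpha$ is of type G by Lemma \ref{tree}(1). Conversely, type G implies $\check\alpha\perp\wt(w\Xo)$. Then $w^{-1}\alpha$ is a positive root of $L(X)$, and $sw\notin W^X$.

So the chains of simple reflections which start at $\Xo$ and avoid type G produce exactly the elements of $W^X$. The chains which return to $\Xo$ produce exactly $W_X$. Compatibility says that $f_{w\Xo}=f_{\Xo}\circ w^{-1}$ for all $w\in W^X$, and the claim follows.
\end{proof}

Given a family $(f_Y)$, we consider the following relation between $m,m'\in\M(X)$:
\begin{equation}\tag{$*_Y$}
\Rad_Ym'=f_Y\,\Rad_Ym.
\end{equation}

\begin{proposition}\label{rankone}
\begin{enumerate}
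\item Let $(f_Y)$ be compatible on $O$. If $(m,m')$ satisfies $(*_Y)$ for all $Y\subset O$, then so does $(T_\alpha m,T_\alpha m')$. The same is true with $Y$ ranging over the orbits of maximal rank in $O$.
\item Let $(f_Y)$ be compatible on $O$, and let $m,m'$ be $K$-invariant. Then $(*_{Y^+})$ implies $(*_Y)$ for all $Y\subset O$.
\item Suppose that $(*_{Y^+})$ holds for some $f_{Y^+}\in R_{Y^+}$ and $K$-invariant $m,m'$ with $\Rad_{Y^+}m\neq0$. Then $f_{Y^+}$ belongs to a family which is compatible on $O$.
\end{enumerate}
\end{proposition}

\begin{proof}
Type G is trivial. In type U, (3) is trivial, and the hypotheses of (1) and of (2) both imply $\rho_Om'=f_{Y^-}*\rho_Om$, by \eqref{typeU} and Lemma \ref{tree}(2) respectively. This gives the conclusions.

In types T and N, put $m''=m'-f_Om$, so that $\Rad_{Y^+}m''=0$. Then $\rho_O(T_\alpha m'')=-\rho_Om''$, and $f_O$ commutes with $T_\alpha$; this gives (1). In (2), $\rho_Om''$ is $K_\alpha$-invariant, hence zero. For (3), apply \eqref{fe} to $m$ and to $m'$ to get
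$$(f_{Y^+}-f_{Y^+}\circ s)\,z^2(1-q\xi^{-1})\,\Rad_{Y^+}m=0,$$
and use Lemma \ref{basic}(1).
\end{proof}

For a family $(f_Y)$ indexed by all orbits, let $\M^f$ be the set of $m\in\M(X)$ for which some $m'$ satisfies $(*_Y)$ for all $Y$. Such an $m'$ is unique by Lemma \ref{basic}(2), and we write $m'=Dm$. Proposition \ref{rankone}(1) gives:
\begin{equation}\label{submodule}
\parbox{0.85\textwidth}{For a compatible family, $\M^f$ is an $\Hk$-submodule of $\M(X)$, and $D:\M^f\to\M(X)$ is $\Hk$-linear.}
\end{equation}
We say that the family \emph{preserves} $\M(X)$ if $\M^f=\M(X)$. We use the same word for $\M(\Omega)$, with $Y$ ranging over the orbits in $\Omega$.

\section{Quotients which vanish on Levi varieties}\label{secsub}

\subsection{The support of a quotient}
Let $Q$ be a non-zero quotient of the $\Hk$-module $\M(X)$. Its \emph{support} $\Sigma$ is the smallest closed $B$-stable subvariety such that $\M(X\smallsetminus\Sigma)\to Q$ is zero.

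\begin{lemma}\label{P1}
Let $\Omega\subset X$ be locally closed and $P_\alpha$-stable, with an equivariant map to $B\backslash P_\alpha=\mathbb P^1$. Let $\Omega^+$ be the preimage of the open $B$-orbit. Then $\M(\Omega)=\Hk_\alpha\M(\Omega^+)$.
\end{lemma}

\begin{proof}
The module $\M(\Omega)$ is spanned by the images of $I_\alpha$-invariant functions. The group $I_\alpha$ has two orbits on $\mathbb P^1(k)$, one of which lies in the open $B$-orbit. If $\phi$ is supported over the other one, then $T_\alpha\phi$ is supported in $\Omega^+$. Since $T_\alpha$ is invertible, we are done.
\end{proof}

Order the weights of $A'$ by a generic dominant real cocharacter. Let $V\subset\Oo$ be an irreducible $G$-submodule which does not vanish on $\Sigma$. Denote by $\lambda(V)$ the largest $A'$-weight whose weight space in $V$ does not vanish on $\Sigma$.

\begin{lemma}\label{topweight}
If $\lambda(V)\neq0$ for some $V$, then $\Sigma$ meets $X_F$ for some non-central $F\in\Oo$.
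\end{lemma}

\begin{proof}
Put $\lambda=\lambda(V)$. We first pass to an extremal weight vector, and then show that it is a highest weight vector.

Let $\mathrm{ev}:X\to V^*$ be the evaluation map. Choose a geometric point $x\in\Sigma$ such that the component $x_\lambda$ of $\mathrm{ev}(x)$ of weight $-\lambda$ is non-zero. Let $e$ be an extremal vector of weight $\lambda$ in an irreducible $G'$-module. The vector $x_\lambda\otimes e$ is fixed by $A'$, so its $G'$-orbit is closed. Hence some invariant polynomial $J$ over $k$, homogeneous of degree $n>0$, does not vanish on it.

The function $F=J(\mathrm{ev}(\cdot)\otimes e)$ lies in $V^n\subset\Oo$, and it is an extremal vector of weight $\mu=n\lambda$. By the maximality of $\lambda$, we have $F(x)=J(x_\lambda\otimes e)\ne0$, and all vectors of $V^n$ of weight $>\mu$ vanish on $\Sigma$.

Suppose that $\langle\mu,\check\alpha\rangle<0$ for a simple root $\alpha$. Then $F$ is the lowest weight vector of an irreducible $L_\alpha$-module $V_1$ of dimension $>1$. Let $V_2$ be the span of the vectors $uv-v$, with $u\in U_{P_\alpha}$ and $v\in V_1$. It is $P_\alpha$-stable and its weights are $>\mu$. So $\Sigma\subset X_2:=\{V_2=0\}$, and $Q$ is an $\Hk_\alpha$-quotient of $\M(X_2)$.

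The open subset $X_1=\{V_1\neq0\}$ of $X_2$ maps $P_\alpha$-equivariantly to $\mathbb P(V_1^*)$. The set $\Sigma\cap X_1$ maps to the $B$-fixed point, because all weight vectors of $V_1$ other than $F$ vanish on $\Sigma$. The $P_\alpha$-orbit of that point is a $\mathbb P^1$; let $\Omega\subset X_1$ be its preimage. Then $\M(X_1)\to Q$ factors through $\M(\Omega)$ and kills $\M(\Omega^+)$. By Lemma \ref{P1} it is zero. This contradicts the minimality of $\Sigma$, since $x\in\Sigma\cap X_1$.

So $\mu$ is dominant, and $F$ is a non-central eigenfunction.
\end{proof}

\subsection{Orbits of quadric type}
Suppose that a $G$-orbit $Z$ has a point $y$ fixed by $A'$. Then the $G'$-orbits in $Z$ are closed in $X^a$. So $G'_y$ is reductive, and we denote its root system by $\Phi_y$.

By the conjugacy of maximal tori in $G'_y$, the $B$-orbits of $Z$ which contain an $A'$-fixed point are the orbits $ywB$, $w\in W$. We call them the \emph{fixed orbits}. They are closed in $Z$: each is swept out by a horocycle under the centre of $G$, and meets $yG'$ in finitely many horocycles. Each of their horocycles contains a unique $A'$-fixed point.

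\begin{definition}
The orbit $Z$ is \emph{of quadric type} if it has such a point $y$ and, in each simple factor of $G'$, the system $\Phi_y$ consists either of all roots or of the long roots in a factor of type $B_n$ $(n\ge1)$ or $G_2$. Here $B_1$ has no long roots.
\end{definition}

In that case $yG'$ is a finite quotient of a product of the quadrics of Theorem \ref{introsub}.

\begin{theorem}\label{invisible}
Let $Z$ be a closed $G$-orbit in $X$. Let $Q$ be a non-zero $\Hk$-quotient of $\M(Z)$ such that $\M(X_F)\to Q$ is zero for all non-central $F\in\Oo$. Then:
\begin{enumerate}
\item $Z$ is of quadric type, and the support of $Q$ is a union of fixed orbits.
\item The ring $R'$ and the elements $T_\alpha$ act on $Q$ by scalars.
\item Suppose that $G'$ acts non-trivially on $Z$. For a $B(k)$-orbit $C$ in a fixed orbit, let $Q_C$ be the image of $\M(C)$ in $Q$. If $Q_C\neq0$, then $Q_C=Q_{C'}$ for another such orbit $C'\ne C$.
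\end{enumerate}
\end{theorem}

\begin{proof}
\emph{The support.} By Lemma \ref{topweight}, $\lambda(V)=0$ for every $V$ which does not vanish on $\Sigma$. So for a suitable regular dominant cocharacter $\nu$ of $A'$, each $x\in\Sigma$ has a limit $x_0=\lim_{t\to\infty}x\nu(t)$ in $X^a$, and $x_0$ is fixed by $A'$.

Take $V$ vanishing on $\bar Z\smallsetminus Z$ but not on $Z$, where $\bar Z$ is the closure in $X^a$. Since $\lambda(V)=0$, some $x_0$ lies in $Z$. Hence the $G'$-orbits in $Z$ are closed, and $x_0\in xG'$ for all $x\in\Sigma$. The attracting set of $x_0$ in this smooth orbit is an affine space with the same tangent space as its closed subset $x_0U$. So $x\in x_0U$, and $\Sigma$ is a union of fixed orbits.

\emph{One simple root.} Let $Y=yB$ be a fixed orbit, where $y$ is a $k$-point fixed by $A'$. Put $Y'=ysB$ and $O=YP_\alpha$, which is closed. Write $Q_Y$, $Q_{Y'}$ and $Q_O=Q_Y+Q_{Y'}$ for the images of the corresponding modules, and assume $Q_Y\ne0$.

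If $\alpha\in\Phi_y$, then $O$ is of type G, so $Y'=Y$ and $T_\alpha=q$ on $Q_Y$.

Let $\alpha\notin\Phi_y$. Then $O$ is of type T or N, with closed orbits $Y$ and $Y'$. Let $n$ be the pairing of $\check\alpha$ with the sum of the positive roots of $\Phi_y$. By \eqref{adm}, $\xi$ acts by $q^{n-1}$ on $Q_Y$ and by $q^{-n-1}$ on $Q_{Y'}$. In type N we have $Y=Y'$, so $n=0$. In type T there are two equivariant maps $O\to\mathbb P^1$, for which the preimages of the open orbit are $O\smallsetminus Y$ and $O\smallsetminus Y'$. By Lemma \ref{P1}, each of $Q_Y$ and $Q_{Y'}$ generates the $\Hk_\alpha$-module $Q_O$. Comparing the values of the central element $\xi+\xi^{-1}$ gives $n=0$ again. So $\xi=q^{-1}$ on $Q_O$. Now \eqref{bern}, with $\theta=\xi$, gives $\tau=0$, that is, $T_\alpha=-1$ on $Q_O$.

It follows that a positive $K_\alpha$-invariant section supported on $yK_\alpha$ maps to zero in $Q$. Its restriction to the closed orbits is $\epsilon+\epsilon'$, where $\epsilon$ and $\epsilon'$ are positive sections supported on $yA_0U$ and $ysA_0U$. They generate the $R$-modules $\M(C)$ and $\M(C')$, where $C=yB(k)$ and $C'=ysB(k)$. Hence $Q_C=Q_{C'}$, and by varying $y$ we get $Q_Y=Q_{Y'}$.

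Suppose that $C=C'$. The $G$-eigenfunctions on $Z$ have the same values at $y$ and $ys$, and their weights have finite index in $\wt(Y)$. So $yA_0U=ysA_0U$. Then $\epsilon'$ is a positive multiple of $\epsilon$, and $Q_C=0$.

\emph{Conclusion.} We have shown that $Q_{ywB}=Q_Y$ for all $w$. Therefore $Q=Q_Y$, which proves (2). Part (3) follows from the last two paragraphs. Moreover, for every $w$, $T_\alpha$ acts by $q$ if and only if $w\alpha\in\Phi_y$. So $\Phi_y$ is a $W$-stable closed subsystem. In each simple factor it is therefore empty, or everything, or the set of long roots.

The group $W/W(\Phi_y)$ embeds in the automorphism group of the spherical variety $(G'_y)^\circ\backslash G'$, which is commutative \cite{Kn91}. This excludes the empty system outside of type $A_1=B_1$. It also excludes the long roots of $C_n$ $(n\geq3)$ and $F_4$, where the quotient is $S_n$, resp.\ $S_3$. This proves (1).
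\end{proof}

Theorem \ref{introsub} is the case $X=Z$, $Q=\pi^I$: by (2), $\Hk$ acts on $Q$ through a commutative quotient.

\section{Operators near an orbit of quadric type}\label{secquad}

\subsection{The homogeneous case}

\begin{proposition}\label{homog}
Let $X=Z$ be homogeneous of quadric type, and let $(f_Y)$ be a compatible family. If $\mathfrak m\M(Z)\subset\M^f$ for a maximal ideal $\mathfrak m$ of $R'$, then the family preserves $\M(Z)$.
\end{proposition}

\begin{proof}
We first recall the Borel orbits on a quadric. It lies in the representation with weights $0,\pm\gamma_1,\dots,\pm\gamma_n$, where $\gamma_1>\dots>\gamma_n$ are the positive short roots ($n=3$ for $G_2$). The roots $\gamma_j-\gamma_{j+1}$ and $\gamma_n$ are simple. There are two closed orbits, of rank zero, and $n$ orbits $Y_j$ of rank one. On $Y_j$ the coordinates of weights $\gamma_1,\dots,\gamma_{j-1}$ vanish and that of weight $\gamma_j$ does not. For $j<n$, the union $Y_j\cup Y_{j+1}$ is an orbit of type U for the root $\gamma_j-\gamma_{j+1}$. The closure of $Y_n$ is an orbit of type T for $\gamma_n$.

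Over $\bar k$, the variety $Z$ is a finite quotient of a product of quadrics and a torus. Let $d(Y)$ be the rank of $\wt(Y)|_{A'}$. If $d(Y)=0$, then $Y$ is closed. If $d(Y)=1$, then $Y$ is open in a $P_\alpha$-orbit $O$ which is either of type U, or closed of type T or N.

We show by induction on the closed $B$-stable subvariety $\Sigma$ that the family preserves $\M(\Sigma)$. Let $Y$ be open in $\Sigma$, and let $m\in\M(Z)$. Choose $m'$ satisfying $(*)$ on $\Sigma\smallsetminus Y$, and put
$$g=f_Y\Rad_Ym-\Rad_Ym'.$$
It suffices to show that $g\in\M(Y)$, for then we can correct $m'$ by $g$. This is clear if $d(Y)=0$.

Let $d(Y)\ge2$. For $a\in\mathfrak m$, the transforms of $D(am)-am'$ vanish on $\Sigma\smallsetminus Y$, and its transform on $Y$ is $ag$. By Lemma \ref{basic}(3), $\mathfrak mg\subset\M(Y)$. The zero locus of $\mathfrak m$ in $\Adm_Y$ has codimension at least two, $\M(Y)$ is free, and $g$ lies in a torsion-free module containing $\M(Y)$. As $R_Y$ is normal, $g\in\M(Y)$.

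Let $d(Y)=1$. If $O$ is closed of type T or N, apply Lemma \ref{basic}(3) to $f_Om-m'$ and the closed set $O$.

If $O=Y\cup Y^-$ is of type U, then $(T_\alpha m,T_\alpha m')$ satisfies $(*)$ on $\bar O\smallsetminus O$, by Proposition \ref{rankone}(1). The family preserves $\M(\bar O\smallsetminus Y)$ by induction. So Lemma \ref{basic}(3) shows that $f_{Y^-}\Rad_{Y^-}T_\alpha m-\Rad_{Y^-}T_\alpha m'$ has compact support. This section is $\Rad_{Y^-}T_\alpha\Phi$ for $\Phi=f_{Y^-}*\rho_Om-\rho_Om'$, and $\Phi(1)=0$. By \eqref{typeU}, $g=\Rad_Y\Phi$ has compact support.
\end{proof}

\subsection{Contraction to the closed orbit}
For the rest of this section, $X$ has a unique closed orbit $Z\ne X$, and $Z$ contains a point $y$ fixed by $A'$. Put $X^\circ=X\smallsetminus Z$.

\begin{lemma}\label{contract}
The variety $X$ is affine. There is an action of $\Gm$ on $X$ by $G$-automorphisms such that $r(x)=\lim_{c\to0}c\cdot x$ is a retraction onto $Z$.
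\end{lemma}

\begin{proof}
The orbit $yG'$ is closed in $X^a$ and disjoint from $X^a\smallsetminus X$. So some $G$-eigenfunction vanishes on $X^a\smallsetminus X$ but not at $y$. It has no zeros on $X$, since every orbit closure contains $Z$. Hence $X$ is affine.

Write $k[X]=\bigoplus_{\lambda\in\Gamma}V_\lambda$, and let $\Gamma_Z$ be the set of $\lambda$ with $V_\lambda|_Z\neq0$. A $G$-invariant valuation with centre $Z$ gives a linear form $v$ which is non-negative on $\Gamma$ and vanishes there exactly on $\Gamma_Z$.

We use the following properties of the spherical roots $\sigma$ of $X$ \cite{Br90,Kn91}. They are non-negative combinations of positive roots of $G$, and $v(\sigma)\le0$. They are linearly independent and pairwise non-acute for a $W$-invariant rational inner product. If $V_\nu\subset V_\lambda V_\mu$, then $\lambda+\mu-\nu$ lies in their span.

Let $\bar\lambda$ be the projection of $\lambda$ to the orthogonal complement of the spherical roots. A positive multiple of $v_0(\lambda)=v(\bar\lambda)$ defines a $\mathbb Z$-grading of the algebra $k[X]$. For dominant $\lambda$, the difference $\lambda-\bar\lambda$ is a non-negative combination of spherical roots. So $v_0\geq v$ on $\Gamma$.

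It remains to show that $v_0=0$ on $\Gamma_Z$. For $\lambda\in\Gamma_Z$, the image of $y$ in $V_\lambda^*$ is non-zero and fixed by $A'$. So some power $V_\lambda^n$ contains a $G$-eigenfunction which does not vanish at $y$. Its weight $\mu\in\Gamma_Z$ is orthogonal to all roots, so $n\bar\lambda=\mu$ and $v_0(\lambda)=0$.
\end{proof}

\subsection{Extension across the closed orbit}\label{ssglue}
Define $(t\phi)(x)=\phi(\varpi^{-1}\cdot x)$. The operator $t$ acts on each $\F_Y$, commuting with $R$. For $Y\subset X^\circ$, the group $\Gm$ acts non-trivially on $Y/U$, because horocycles are closed. So $1-t$ is injective on $\Rad_Y\M(X)$, by the argument of Lemma \ref{basic}(1).

The group $\varpi^{\mathbb Z}$ acts freely and properly on $X^\circ(k)$, and the quotient is proper over $Z(k)$. Summation over this group identifies
$$\N:=\M(X^\circ)/(1-t)\M(X^\circ)\quad\text{with}\quad C_c^\infty(X^\circ/\varpi^{\mathbb Z})^I.$$
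For $m\in\M(X)$, the element $(1-t)m$ lies in $\M(X^\circ)$. By telescoping, its class in $\N$ is $r^*(m|_Z)$.

Suppose that we are given a compatible family on $X^\circ$ which preserves $\M(X^\circ)$. Its operator $D^\circ$ commutes with $t$, so it acts on $\N$.

\begin{lemma}\label{glue}
Suppose that a family $(f_Y)_{Y\subset Z}$ preserves $\M(Z)$, with operator $D_Z$. If
$$\omega:=D^\circ r^*-r^*D_Z:\ \M(Z)\to\N$$
is zero, then the union of the two families preserves $\M(X)$.
\end{lemma}

\begin{proof}
Given $m$, choose $m'$ with $m'|_Z=D_Z(m|_Z)$. By hypothesis,
$$D^\circ(1-t)m-(1-t)m'=(1-t)m''$$
for some $m''\in\M(X^\circ)$. The pair $(m,m'+m'')$ satisfies $(*_Y)$ for $Y\subset Z$. It also does for $Y\subset X^\circ$, where we may cancel $1-t$.
\end{proof}

\begin{proposition}\label{fixed}
If $G'$ acts trivially on $Z$, the given family extends to a compatible family on $X$ which preserves $\M(X)$.
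\end{proposition}

\begin{proof}
Here $Z$ is a single $B$-orbit, of type G for every root, so we need just one function $f_Z$. The fibres of $r$ are cones of positive dimension. By Borel's fixed point theorem, $U$ fixes a geometric point of $X^\circ$. The $G$-orbit $Z_1$ of this point is horospherical. Its $U$-fixed locus $Y_1$ is a $B$-orbit, and $Z_1(k)=Y_1(k)G'(k)$.

Lift $f_{Y_1}$ to $R$, and let $f_Z$ be the image of the lift in $R_Z$. Let $D_Z$ be multiplication by $f_Z$. The transform $\Rad_{Y_1}$ is restriction of functions, so $\omega(\psi)$ vanishes on $Y_1(k)$ for every $\psi\in\M(Z)$. The map $\omega$ is $\Hk$-linear, hence extends to a $G$-morphism, and $\M(Z)$ is already a representation of $G$ on which $G'$ acts trivially. So $\omega(\psi)$ is $G'(k)$-invariant, and vanishes on $Z_1(k)$.

Let $E\subset X^\circ(k)$ be the common zero set of the functions $\omega(\psi)$. It is closed and $G(k)$-stable. It is also open. Indeed, the characteristic functions of the $A_0$-orbits on $Z(k)$ are translates of finitely many of them, so their images under $\omega$ form a locally finite family of locally constant functions. Since $E\supset Z_1(k)$, it follows from \eqref{dense} that $E=X^\circ(k)$. So $\omega=0$, and Lemma \ref{glue} applies.
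\end{proof}

\begin{proposition}\label{quadric}
Suppose that $G'$ acts non-trivially on $Z$. Let $(f_Y)$ be a compatible family on $X$ which preserves $\M(X^\circ)$, $\M(Z)$, and $\M(X_F)$ for all non-central $F\in\Oo$. Then it preserves $\M(X)$.
\end{proposition}

\begin{proof}
Suppose that $Q=\M(X)/\M^f$ is non-zero. By \eqref{submodule}, it satisfies the hypotheses of Theorem \ref{invisible}. The map $\omega$ kills the image of $\M^f$, so it factors through $Q$. We show that $\omega=0$, which contradicts Lemma \ref{glue}.

For an open $B(k)$-stable $\Omega\subset Z(k)$, let $\N(\Omega)\subset\N$ be the Jacquet module of the functions supported over $\Omega$. Multiplication by $f_Y$ respects the decomposition of $Y(k)$ into $B(k)$-orbits. So Lemma \ref{basic}(2) gives $\omega(\M(\Omega))\subset\N(\Omega)$.

Let $\Omega_0$ be the complement of the fixed orbits. For $C$ and $C'$ as in Theorem \ref{invisible}(3),
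$$\omega(Q_C)\subset\N(\Omega_0\cup C)\cap\N(\Omega_0\cup C')=\N(\Omega_0).$$
The module $\N(\Omega_0)$ is filtered by spaces of compactly supported sections on $A$-spaces which map to the spaces $(Y/U)(k)$, $Y\subset\Omega_0$. No $A'$-orbit in such a $(Y/U)(k)$ is relatively compact. Hence $\N(\Omega_0)$ has no eigenvector for $R'$. But $R'$ acts on $Q$ by a character, and the $Q_C$ span $Q$. So $\omega=0$.
\end{proof}

\section{Unramified vectors and endomorphisms}\label{secproof}

\subsection{The induction}

\begin{theorem}\label{induction}
Let $X$ be a quasi-affine spherical $G$-variety.
\begin{enumerate}
\item[(A)] The map $\Rad_{\Xo}$ is injective on $\M(X)^K$.
\item[(B)] Every $f\in\zz(X)$ is the member $f_{\Xo}$ of a compatible family which preserves $\M(X)$.
\end{enumerate}
\end{theorem}

Note that (A) gives a uniqueness statement. Suppose that an $\Hk$-endomorphism $D$ satisfies $\Rad_YD=f_Y\Rad_Y$ for all $Y$. Then $f_{\Xo}$ determines $D$ on $\M(X)^K$. This determines all the $f_Y$ by Lemma \ref{basic}(1), and hence $D$ itself.

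\begin{proof}
We use induction on the semisimple rank of $G$ and, for fixed $G$, on the number of $G$-orbits. So the theorem holds for all Levi varieties.

For non-central $F$ and $m\in\M(X)^K$, let $m_n\in\M(X_F)=\M(X_L)$ be the class of the restriction of $m$ to $\{|F|=q^n\}$. It is $K\cap L$-invariant. For $Y\subset X_F$, the section $\Rad_Ym_n$ is the restriction of $\Rad_Ym$ to $\{|F|=q^n\}$. Observe also that if $G'$ acts non-trivially on a $G$-orbit $Z$, then $\Zo\subset X_F$ for some non-central $F$.

\smallskip
\emph{Step 1: proof of} (A). Let $m\in\M(X)^K$ with $\Rad_{\Xo}m=0$. By induction, $m_n=0$ for all $F$ and $n$. So $\Rad_{\Zo}m=0$ whenever $G'$ acts non-trivially on $Z$. By Corollary \ref{Kgen}, the transforms of $m$ vanish outside the fixed locus of $G'$.

By Lemma \ref{basic}(2), $\theta_am=\delta^{-1/2}(a)m$ for $a\in A'$. Also $T_\alpha m=qm$ for all $\alpha$. So the Hecke algebra of the affine Weyl group acts on $m$ as on the trivial representation. Therefore $m$ is fixed by all parahoric subgroups containing $I$, and hence by $U(k)$. Now $\Rad_{\Xo}m=0$ forces $m$ to vanish on $\Xo(k)$, and $m=0$ by \eqref{dense}.

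\smallskip
\emph{Step 2: reductions for} (B). If $X$ has several closed orbits, it is covered by proper $G$-stable open subsets. The families on these agree on overlaps, by uniqueness, and their union preserves $\M(X)$. So assume that $X$ has a unique closed orbit $Z$. If $X^\circ=X\smallsetminus Z$ is non-empty, induction gives a family on $X^\circ$, with operator $D^\circ$.

Suppose that $G'$ acts trivially on $Z$. If $X=Z$, we take multiplication by $f$. Otherwise we apply Proposition \ref{fixed}. From now on, $G'$ acts non-trivially on $Z$.

\smallskip
\emph{Step 3: the operator on $K$-invariants.} By Lemma \ref{top}, $f$ defines a compatible family on the orbits of maximal rank. For each non-central $F$, its restriction to $X_F$ is such a family for $X_L$. By induction it extends to a family $(f^F_Y)_{Y\subset X_F}$ which preserves $\M(X_F)$. Let $D_F$ be the corresponding operator.

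The pairs $(m,m')$ which satisfy $(*_Y)$ for all $Y$ of maximal rank form an $\Hk$-module, by Proposition \ref{rankone}(1). It contains the graphs of $D^\circ$ and of the $D_F$. If $\Zo\subset X_F$, then Corollary \ref{Kgen} gives
$$\M(X)^K=\M(X^\circ)^K+e_K\M(X_F).$$
So for each $m\in\M(X)^K$ there is $m'\in\M(X)^K$ with $\Rad_{\Xo}m'=f\,\Rad_{\Xo}m$. It is unique by (A).

\smallskip
\emph{Step 4: the family.} We claim that these pairs $(m,m')$ satisfy $\Rad_Ym'=f_Y^F\,\Rad_Ym$ for all non-central $F$ and all $Y\subset X_F$.

The module $\M(X_F)$ is graded by the value of $|F|$, and $K\cap L$-invariance is a homogeneous condition. The operator $D_F$ shifts degrees by a bounded amount, because the $f_Y^F$ do. So $\sum_nD_Fm_n$ has well-defined homogeneous components $m''_n$, and they are $K\cap L$-invariant. They have the same transforms on $\Xo$ as the $m'_n$. By (A) for $X_L$, we get $m_n''=m_n'$, which proves the claim.

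The claim applies in particular to $Y=\Zo$. We descend from $\Zo$ to the other orbits of $Z$ by Proposition \ref{rankone}(2) and (3). This gives functions $f_Y$, $Y\subset Z$, such that all our pairs satisfy $(*_Y)$. This property determines $f_Y$, by Lemma \ref{basic}(1). So the result does not depend on the path of descent, and the same proposition shows that the family is compatible on $Z$.

Together with the family on $X^\circ$, we obtain a compatible family on $X$. It agrees with $(f_Y^F)$ on every $X_F$. For $Y\subset Z$ this follows from the claim and Lemma \ref{basic}(1). For $Y\subset X^\circ$ it follows in the same way, using $m\in\M(X^\circ)^K$.

\smallskip
\emph{Step 5: conclusion.} By \eqref{submodule}, $Q=\M(X)/\M^f$ is an $\Hk$-module. Both $\M(X^\circ)$ and all the $\M(X_F)$ map to zero in it. Suppose that $Q\ne0$. By Theorem \ref{invisible}, $Z$ is of quadric type and $R'$ acts on $Q$ by a character. If $X=Z$, this contradicts Proposition \ref{homog}.

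If $X\ne Z$, the theorem holds for $Z$ by induction. We have $f_{\Zo}\in\zz(Z)$ by Lemma \ref{top}, and a compatible family on $Z$ is determined by $f_{\Zo}$. So our family preserves $\M(Z)$, and we contradict Proposition \ref{quadric}.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
By (B) and \eqref{submodule}, $f$ defines an $\Hk$-endomorphism of $\M(X)$, that is, a $G$-endomorphism $D_f$ of $C_c^\infty(X)_\ur$. Uniqueness was noted after Theorem \ref{induction}. It implies that $f\mapsto D_f$ is a homomorphism of algebras. It also implies the last assertion, since $z\in R^W$ multiplies every $\Rad_Y$ by its restriction to $\Adm_Y$. Injectivity holds already on $K$-invariants, by Lemma \ref{basic}(1).
\end{proof}

\begin{proof}[Proof of Corollary \ref{conj}]
It remains to show that every geometric endomorphism $D$ is of the form $D_f$; we follow \cite[\S6.3]{Sa08}. Let $\Rad_{\Xo}D=f\,\Rad_{\Xo}$, with $f$ rational. Since $\M(X)^K$ is finite over $R^W$, the function $f$ is integral over $R_{\Xo}$, hence regular. By Proposition \ref{rankone}(2) and (3), it extends to a compatible family on the open $G$-orbit, as in Step 4 above. So $f\in\zz(X)$ by Lemma \ref{top}, and $D=D_f$ on $K$-invariants by (A).
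\end{proof}

\subsection{Parameters of periods}\label{sscons}
Let $\iota:\Adm_X/W_X\to A^*/W$ be the natural finite map.

\begin{corollary}
\begin{enumerate}
\item Let $\pi$ be an irreducible subquotient of an unramified principal series with parameter $\chi\in A^*/W$. Then $\mathrm{Hom}_G(C_c^\infty(X),\pi)$ is canonically a direct sum of subspaces indexed by $\iota^{-1}(\chi)$. The same holds for the higher Ext groups.
\item For every $a\in\Adm_X/W_X$ there is a non-zero functional on $C_c^\infty(X)^K$ on which each $D_f$ acts by $f(a)$. So for every $\chi$ there are at least $|\iota^{-1}(\chi)|$ linearly independent $\Hk(G,K)$-eigenfunctionals with eigenvalue $\chi$.
\end{enumerate}
\end{corollary}

\begin{proof}
The spaces in (1) are finite-dimensional $\zz(X)$-modules on which $\CC[A^*]^W$ acts through $\chi$; take generalized eigenspaces. Part (2) is Nakayama's lemma for the faithful finite $\zz(X)$-module $\M(X)^K$.
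\end{proof}

\begin{remark}
Quasi-affineness is no restriction for homogeneous spaces. Every spherical $H\backslash G$ is the quotient of a quasi-affine spherical $S\times G$-variety $\tilde X$ by a split torus $S$, and the compactly supported sections of its unramified line bundles are the $(S,\psi)$-coinvariants of $C_c^\infty(\tilde X)$, for unramified characters $\psi$ \cite[\S\S2.1, 4.1]{Sa08}. The operators $D_f$ commute with $S$. So the specialization of $\zz(\tilde X)$ at $\psi$ acts on the unramified component of each of these representations.
\end{remark}

\begin{thebibliography}{DHS21}

\bibitem[BZSV]{BZSV} D.~Ben-Zvi, Y.~Sakellaridis and A.~Venkatesh, \emph{Relative Langlands duality.} Preprint, 2024, arXiv:2409.04677.

\bibitem[Bo26]{Bo26} P.~Boisseau, \emph{Distinction of unramified representations and relative Langlands duality.} Preprint, 2026, arXiv:2612.33428.

\bibitem[Bo76]{Bo76} A.~Borel, \emph{Admissible representations of a semi-simple group over a local field with vectors fixed under an Iwahori subgroup.} Invent.\ Math.\ 35 (1976), 233--259.

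\bibitem[Br90]{Br90} M.~Brion, \emph{Vers une g\'en\'eralisation des espaces sym\'etriques.} J.\ Algebra 134 (1990), 115--143.

\bibitem[BLV86]{BLV86} M.~Brion, D.~Luna and Th.~Vust, \emph{Espaces homog\`enes sph\'eriques.} Invent.\ Math.\ 84 (1986), 617--632.

\bibitem[BK98]{BK98} C.~Bushnell and P.~Kutzko, \emph{Smooth representations of reductive $p$-adic groups: structure theory via types.} Proc.\ London Math.\ Soc.\ 77 (1998), 582--634.

\bibitem[DHS21]{DHS21} P.~Delorme, P.~Harinck and Y.~Sakellaridis, \emph{Paley--Wiener theorems for a $p$-adic spherical variety.} Mem.\ Amer.\ Math.\ Soc.\ 269 (2021), no.\ 1312.

\bibitem[GN10]{GN10} D.~Gaitsgory and D.~Nadler, \emph{Spherical varieties and Langlands duality.} Mosc.\ Math.\ J.\ 10 (2010), 65--137.

\bibitem[Kn91]{Kn91} F.~Knop, \emph{The Luna--Vust theory of spherical embeddings.} Proceedings of the Hyderabad Conference on Algebraic Groups, 225--249, Manoj Prakashan, Madras, 1991.

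\bibitem[Kn94]{Kn94} F.~Knop, \emph{A Harish-Chandra homomorphism for reductive group actions.} Ann.\ of Math.\ 140 (1994), 253--288.

\bibitem[Kn95]{Kn95} F.~Knop, \emph{On the set of orbits for a Borel subgroup.} Comment.\ Math.\ Helv.\ 70 (1995), 285--309.

\bibitem[Lu89]{Lu89} G.~Lusztig, \emph{Affine Hecke algebras and their graded version.} J.\ Amer.\ Math.\ Soc.\ 2 (1989), 599--635.

\bibitem[Ne84]{Ne84} L.~Ness, \emph{A stratification of the null cone via the moment map.} With an appendix by D.~Mumford. Amer.\ J.\ Math.\ 106 (1984), 1281--1329.

\bibitem[Sa08]{Sa08} Y.~Sakellaridis, \emph{On the unramified spectrum of spherical varieties over $p$-adic fields.} Compos.\ Math.\ 144 (2008), 978--1016; arXiv:math/0606130.

\bibitem[Sa13]{Sa13} Y.~Sakellaridis, \emph{Spherical functions on spherical varieties.} Amer.\ J.\ Math.\ 135 (2013), 1291--1381.

\bibitem[SV17]{SV17} Y.~Sakellaridis and A.~Venkatesh, \emph{Periods and harmonic analysis on spherical varieties.} Ast\'erisque 396 (2017).

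\end{thebibliography}
\end{document}
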